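\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\genus}{genus}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ti}{\tilde}

\title{Entropy zero conservative homeomorphisms of closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
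Franks and Handel decomposed entropy zero area preserving diffeomorphisms of $S^2$ into invariant annuli. We prove such a structure theorem for non-wandering homeomorphisms of every closed orientable surface and, after passing to an iterate, in every isotopy class. Only torus maps without periodic points are excluded. The one new feature is a family of transitive open sets without periodic points, whose number is at most the genus. For Hamiltonian homeomorphisms this family is empty and all four conclusions of the Franks--Handel theorem hold unchanged. As an application, the rotation vector of an entropy zero Hamiltonian homeomorphism exists everywhere and is continuous.
\end{abstract}

\section{Introduction and Statement of Results}

An area preserving flow on a closed surface is assembled from fixed points, annuli of closed orbits, finitely many transitive regions of positive genus, and orbits that begin and end at the fixed point set. Franks and Handel \cite[Theorem 1.2]{FH} showed that on $S^2$, where there is no room for transitive regions, entropy zero area preserving $C^\infty$ diffeomorphisms have the same structure. Le Calvez and Tal \cite[Theorem M]{LT1} extended the decomposition to non-wandering homeomorphisms of $S^2$, and later gave a version that allows wandering points \cite{LT2}. Franks and Handel expected a similar theory in higher genus, and suggested that much of theirs might survive for Hamiltonian maps. We confirm both expectations for their main theorem.

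Let $S$ be a closed connected oriented surface. A homeomorphism is \emph{non-wandering} if it has no wandering open set, as is the case if it preserves area.

\medskip
\noindent{\bf Standing Hypothesis:} \emph{$F:S\to S$ is an orientation preserving non-wandering homeomorphism with entropy zero. It has a fixed point, and it is isotopic to a product of non-zero powers of Dehn twists about a possibly empty set $\cR$ of disjoint, essential, non-parallel simple closed curves.}
\medskip

The second sentence is a normalization. It is automatic on $S^2$. In genus at least two it holds for an iterate whose exponent is bounded in terms of the genus, by Nielsen--Thurston theory \cite{FLP} and the Lefschetz formula. On the torus it holds for an iterate as soon as there is a periodic point. We write $\M=S\setminus\Fix(F)$.

\begin{thm}\label{main}
There is a collection $\cA\cup\V$ of pairwise disjoint connected $F$-invariant open subsets of $\M$, whose union is dense in $\M$, with the following properties.
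\begin{enumerate}
\item $\cA$ is the set of maximal $F$-invariant open annuli in $\M$.
\item Each $V\in\V$ has positive genus and contains no periodic point, and $F^q|_V$ is topologically transitive for every $q\ge1$. In particular $\V$ has at most $\genus(S)$ elements.
\item If $z$ lies in no element of $\cA\cup\V$, then $\omega(z)$ and $\alpha(z)$ are contained in components $F_+(z)$ and $F_-(z)$ of $\Fix(F)$.
\item If $U\in\cA$, then $F_+$ and $F_-$ are constant on each component of the frontier of $U$ in $\M$.
\end{enumerate}
\end{thm}

The bound in (2) is attained by time one maps of area preserving flows. The theorem applies to every iterate of $F$, so it can be renormalized as in \cite{FH}. The remaining conclusion of \cite[Theorem 1.2]{FH} describes the annuli in terms of recurrence.

\begin{defn}[\cite{FH}]
An open disk $D$ is \emph{free} if $F(D)\cap D=\emptyset$. Let $\W_0$ be the set of $x$ such that $x$ and $F^n(x)$ lie in a common free disk for some $n\neq0$. The set $\W$ of \emph{weakly free disk recurrent} points is the union of the sets $\Int_\M\cl_\M(W_0)$ over the components $W_0$ of $\W_0$.
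\end{defn}

If $I$ is an isotopy from the identity to $F$, let $I^n(x)$ be the trajectory from $x$ to $F^n(x)$. The \emph{rotation vector} $\rho(x)\in H_1(S,\R)$ is defined by $\langle\eta,\rho(x)\rangle=\lim\frac1n\int_{I^n(x)}\eta$ for closed $1$-forms $\eta$, when these limits exist. We call $F$ \emph{Hamiltonian} if it preserves an area measure $\mu$ and $\int\rho\,d\mu=0$ for some $I$. Such a map has a fixed point with contractible trajectory (see \cite{F} for the torus), so it satisfies the Standing Hypothesis whenever its entropy is zero.

\begin{thm}\label{ham}
If $F$ is Hamiltonian and has entropy zero, then $\V=\emptyset$ and $\bigcup_{U\in\cA}U=\W$.
\end{thm}

Thus \cite[Theorem 1.2]{FH} holds in full for Hamiltonian homeomorphisms of every closed orientable surface. Our application is the analogue of \cite[Theorem 1.5]{FH}.

\begin{thm}\label{rot}
If $F$ is Hamiltonian and has entropy zero, then $\rho(x)$ exists for every $x\in S$. The function $\rho$ is continuous, and the limit defining it is uniform.
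\end{thm}

Some related results in positive genus are known. Alizadeh and Shelukhin \cite[Theorem 3.15]{AS} obtain one invariant annulus with non-trivial rotation interval for each non-trivial entropy zero Hamiltonian diffeomorphism. They report that this is a special case of forthcoming work of Guih\'eneuf, Le Calvez, Passeggi and Tal. We have not seen that work, and it may overlap with ours. Invariant open sets in higher genus are studied in \cite{KT}, and maps with finitely many periodic points in \cite{L2}.

To see how the two kinds of sets arise, consider an orbit of a flow that returns to a transversal, and close it up to a loop. Either the orbit is periodic, or it has non-zero algebraic intersection with this loop. Section~\ref{sec:tracks} proves this alternative for homeomorphisms, using the forcing theory of \cite{LT1,LT2}. The method of following trajectories through the band of leaves that meet a loop comes from \cite{LT2,Lel,GLP}. Sections~\ref{sec:annuli} and~\ref{sec:inter} turn the alternative into a decomposition when $\cR=\emptyset$. Section~\ref{sec:twist} finds an invariant annulus about each curve of $\cR$, along which we can cut. It uses the domain covers of \cite{FH} and a forcing argument related to the one in \cite{L2}.

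\section{Annulus maps and sphere maps}\label{sec:cited}

Birecurrent points of a non-wandering homeomorphism are dense, and they are birecurrent for every iterate.

Every map that we study is obtained from $F$ by restricting to invariant open sets, lifting to covers, and adding fixed ends, boundary circles, or collars on which the map is a product. An ergodic probability measure for such a map is either carried by the added set or is a countable-to-one extension of an $F$-invariant measure. It therefore has entropy zero. So none of these maps has a topological horseshoe in the sense of \cite{LT2}, and those on compact spaces have entropy zero.

Let $h$ be an annulus homeomorphism that is isotopic to the identity, with a chosen lift. Rotation numbers are computed along the times at which the orbit lies in a compact set. A point is \emph{non-escaping} if its $\alpha$-limit set or its $\omega$-limit set is non-empty.

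\begin{thm}[{\cite[Theorem A]{LT2}}]\label{cont}
Suppose that the annulus is open and that $h$ has no horseshoe. Each $z$ with $\omega(z)\ne\emptyset$ has a forward rotation number $r(z)$, which is shared by those points of $\omega(z)$ that have one. The same holds for $h^{-1}$. On the set of non-wandering non-escaping points, the forward rotation number and the negative of the backward one define a single continuous function $r$.
\end{thm}

We apply this to annuli with boundary by attaching collars.

\begin{thm}\label{PB}
Suppose that the annulus is open, half open or closed, and that $h$ has recurrent points with rotation numbers $r_1<r_2$.
\begin{enumerate}
\item Either some essential simple closed curve in the interior is disjoint from its image, or every rational in $(r_1,r_2)$ is the rotation number of a periodic point.
\item If $h$ has no horseshoe, then one end of the interior has a neighborhood whose forward orbit misses a neighborhood of the other end.
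\end{enumerate}
\end{thm}

\begin{proof}
Item (1) is the Poincar\'e--Birkhoff theorem as stated in \cite[Theorem 2.1]{GLP}. Suppose that (2) fails. Then there is no curve as in (1), so the interior carries two rotation numbers. Moreover its two ends lie in one Birkhoff recurrence class. By \cite[Proposition D]{LT2} these two properties imply that there is a horseshoe.
\end{proof}

We will often use the following observation. If $O$ is a connected inessential open subset of the annulus and $h^q(O)=O$, then the lift of $h^q$ translates each lift of $O$ by some integer $p$. All recurrent points of $O$ then have rotation number $p/q$.

\begin{thm}[{\cite[Theorem M]{LT1}}]\label{sphere}
Theorem~\ref{main} holds for $S=S^2$, with $\V=\emptyset$.
\end{thm}

By Zorn's lemma, every invariant open annulus in $\M$ lies in a maximal one. Indeed, by Brouwer's theorem each inclusion between two such annuli is essential, so the union of a chain is an annulus.

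\section{Transverse foliations}\label{sec:fol}

Let $f$ be one of the maps allowed in Section~\ref{sec:cited}, on a surface without boundary. Let $I$ be an isotopy from the identity to $f$, and let $\Fix(I)$ be the set of points with constant trajectory. By \cite{BCR} we can replace $I$ by a \emph{maximal} isotopy, with homotopic trajectories and a fixed set at least as large. Maximality means that for each component $N$ of the complement of $\Fix(I)$, the lift $\ti f:\ti N\to\ti N$ to the universal cover determined by $I$ has no fixed point. By Brouwer theory, every $\ti f$-orbit then tends to infinity, and an $\ti f$-free disk is disjoint from all its iterates.

Fix such an $N$. It will always be non-compact, so its covering group $G$ is free and it has a complete hyperbolic metric without cusps. The map $\ti f$ commutes with $G$. A \emph{translate} is an image under an element of $G$. We write $a\cdot b$ for the algebraic intersection number of loops, or of elements of $G$.

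By \cite{L1} there is a $G$-invariant oriented foliation of $\ti N$ such that each $\ti z$ is joined to $\ti f(\ti z)$ by a \emph{transverse} path, meaning one that crosses the leaves from right to left. Each leaf $\phi$ bounds closed half planes $L(\phi)$ and $R(\phi)$, and $\ti f(L(\phi))\subset\Int L(\phi)$.

\begin{defn}
The ordered set of leaves met by a transverse path is a \emph{segment} if the path is defined on a compact interval, and a \emph{track} if it is defined on $\R$. A segment is determined by its end leaves and is written $[\phi,\psi]$. The orbit of $\ti z$ determines a track $\gamma(\ti z)$, which we call an \emph{orbit track}. Two segments \emph{cross} if neither contains an end leaf of the other and transverse arcs representing them have non-zero algebraic intersection number. A track is \emph{simple} if none of its segments crosses a translate of one of its segments. It is \emph{recurrent} if each of its half lines contains a translate of each of its segments.
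\end{defn}

A crossing is a transverse intersection in the sense of \cite{LT1}, and it persists when the segments are enlarged. For a segment $\sigma$, the condition $\sigma\subset\gamma(\ti z)$ is open in $\ti z$. Every orbit that starts near $\ti z$ crosses the leaf through $\ti z$ between times $-1$ and $1$.

We call $\ti z$ birecurrent if its image $z\in N$ is. A \emph{return sequence} for $\ti z$ is a sequence $g_j\in G$ with $g_j^{-1}\ti f^{n_j}(\ti z)\to\ti z$ and $n_j\to+\infty$. If $\sigma\subset\gamma(\ti z)$, then for large $j$ the segment $g_j\sigma$ lies in $\gamma(\ti z)$, as far beyond $\sigma$ as we like. The same holds in backward time, so birecurrent points have recurrent tracks.

\begin{thm}[{\cite[Theorem N]{LT2}, \cite[Proposition 20]{LT1}}]\label{forcing}
Since $f$ has no horseshoe, every orbit track is simple. If segments $[\phi_1,\psi_1]$ and $[\phi_2,\psi_2]$ of orbit tracks cross, then $[\phi_1,\psi_2]$ is a segment of an orbit track.
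\end{thm}

\begin{cor}\label{nocross}
If $f|_N$ is non-wandering, then no two segments of orbit tracks cross.
\end{cor}

\begin{proof}
Suppose that $\sigma_1$ and $\sigma_2$ cross. We may assume that they lie in tracks of birecurrent points. Extend $\sigma_1$ backward past a translate of $\sigma_1$, and $\sigma_2$ forward past a translate of $\sigma_2$. Theorem~\ref{forcing} gives an orbit track that contains both translates, and this track is not simple.
\end{proof}

For a segment $[\phi,\psi]$ of an orbit track, let $O[\phi,\psi]$ be the union of all $\ti f$-iterates of $R(\phi)\cup L(\psi)$. This set is open, connected and invariant. A \emph{wall} is a properly embedded line in it that begins with a half leaf of $\phi$ and ends with a half leaf of $\psi$.

\begin{lemma}\label{pingpong}
No segment $\sigma$ contains two disjoint translates $a\sigma$ and $b\sigma$ of itself.
\end{lemma}

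\begin{proof}
Otherwise $a\neq1$ fixes a leaf of $\sigma$, and this leaf covers a closed leaf of $N$. The segments $a^nb\sigma\subset\sigma$, $n\ge0$, are pairwise disjoint and each contains a lift of that closed leaf. But a compact arc meets only finitely many of these lifts.
\end{proof}

\section{Periodic tracks}\label{sec:tracks}

If $T\in G$ and $[\phi,T\phi]$ is a segment, then $\ell=\bigcup_kT^k[\phi,T\phi]$ is a \emph{periodic} track. Each segment $[\psi,T\psi]\subset\ell$ is a \emph{period}, and the union $B$ of the leaves of $\ell$ is its \emph{band}. We keep this notation throughout the section. Choose oriented coordinates $B=\R^2$ in which the leaves are vertical and $T(x,y)=(x+1,y)$, and use $x$ to identify $\ell$ with $\R$. The $x$-axis $\Gamma$ is a properly embedded transverse line in $\ti N$, and its translates are locally finite. Each component of $\ti N\setminus B$ is a half plane bounded by a leaf, and lies above or below $\Gamma$. A transverse path that leaves $B$ never returns.

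A \emph{passage} through $B$ is a segment whose end leaves, and no others, lie outside $\ell$. An arc representing it meets $B$ in the graph of a function $h:(s,t)\to\R$, where $-\infty\le s<t\le\infty$. The sets $\R\times[-c,c]$ are closed in $\ti N$, so $h$ tends to $+\infty$ or $-\infty$ at each end. If the two limits differ, the passage is an upward or downward \emph{traverse}. A passage is \emph{long} if $t-s>1$, and \emph{finite} if $s$ and $t$ are finite.

\begin{lemma}\label{passage}
\begin{enumerate}
\item A long passage that is not a traverse crosses its $T$-image.
\item A long traverse crosses a translate of every traverse in the opposite direction.
\item A finite traverse crosses a segment of $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $h$ enters $B$ at $s$, and that $h_1$ leaves $B$ at $t_1$ on the same side of $\Gamma$, say below. We claim that $s$ and $t_1$ are finite. By symmetry, suppose that $s=-\infty$, and fix $x_0$ and $x_1$ in the domains of $h$ and $h_1$. For all large $k$, the function $h(x-k)-h_1(x)$ is negative at $x_1$ and positive near $\min(t_1,x_0+k)$. So infinitely many translates of one compact arc meet another, which is impossible.

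It follows that the passages in (1) and (2) are finite. In (1) compare the passage with its $T$-image. In (2) apply a power of $T$ so that the two domains overlap. In both cases the four end leaves are distinct, and the difference of the two functions has opposite infinite limits at the two ends of their common domain. So the segments cross. For (3), use the segment $[s-1,t+1]$.
\end{proof}

\begin{lemma}\label{rigid}
\begin{enumerate}
\item If $\ell$ is simple and $g\ell$ contains a period of $\ell$, then $g$ commutes with $T$ and $g\ell=\ell$.
\item Let $\gamma$ be a simple recurrent track that contains a period of $\ell$. If every segment of $\gamma$ has a translate in $\ell$, then $\gamma=\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{pingpong}, no half line of one of $\ell$ and $g\ell$ lies in a segment of the other. If $g\ell$ left $B$ in both directions it would therefore contain a long finite passage, contrary to Lemma~\ref{passage}. Hence $\ell$ and $g\ell$ have a common half line. Both $T$ and $T'=gTg^{-1}$ preserve the germ of this half line, so some leaf meets both $T'^n\Gamma$ and $TT'^n\Gamma$.

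Suppose that $g$ does not commute with $T$. Then $T'^n\Gamma$ converges to a point at infinity that $T$ does not fix. For large $n$, one side $\Delta$ of $T'^n\Gamma$ is thus disjoint from $T\Delta$. A leaf that meets both lines has the same end in $\Delta$ and in $T\Delta$, a contradiction. So $g$ and $T$ lie in a cyclic group. Then $g\ell$ is $T$-invariant and hence contains $\ell$. A power of $g$ preserves $\ell$, so $g\ell=\ell$.

(2) There are segments of $\gamma$ that contain arbitrarily many disjoint translates of the given period. By Lemma~\ref{pingpong}, their translates in $\ell$ are arbitrarily long. So every segment of $\ell$ has a translate in $\gamma$, and $\ell$ is simple. Any segment of $\gamma$ that contains the given period lies in some $g\ell$, and $g\ell=\ell$ by (1). Thus $\gamma\subset\ell$. By Lemma~\ref{pingpong} again, neither half line of $\gamma$ is bounded in $\ell$.
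\end{proof}

\begin{lemma}\label{count}
Let $\gamma$ be a track that contains no downward traverse of any translate of $B$. Suppose that $\sigma=[\phi,\psi]\subset\gamma$ has no translate in $\ell$, and that $g\sigma\subset\gamma$ comes after $\sigma$. If $[\phi,g\phi]$ contains $m\ge0$ disjoint upward traverses of translates of $B$, then $T\cdot g\ge m$.
\end{lemma}

\begin{proof}
Let $\ell'$ be the periodic track generated by $[\phi,g\phi]$, and let $\Gamma'$ be its transverse line. No $g^k\sigma\subset\ell'$ lies in a translate of $\ell$. So if $\ell'$ meets a translate $aB$, it does so in a passage contained in some $g^k[\phi,g\psi]\subset g^k\gamma$. Hence $a\Gamma\cdot\Gamma'$ is $1$ if this passage is an upward traverse, and is $0$ otherwise. The number $T\cdot g$ is the sum of these terms over $a\in\langle g\rangle\backslash G/\langle T\rangle$, and the $m$ given traverses contribute to different terms.
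\end{proof}

The following is the alternative described in the introduction.

\begin{cor}\label{alt}
Let $\gamma$ be the track of a birecurrent point, and let $g_j$ be a return sequence for that point.
\begin{enumerate}
\item If $\gamma$ contains a period of $\ell$ and $\gamma\ne\ell$, then $\gamma$ contains a long traverse of $B$, and $T\cdot g_j\ne0$ for all large $j$.
\item If every segment of $\gamma$ has a translate in $\ell$, then $\gamma$ is periodic.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By Lemma~\ref{rigid}(2), some segment $\sigma\subset\gamma$ has no translate in $\ell$. By recurrence $\gamma$ leaves $B$ in both directions, so it contains a long passage. By Lemma~\ref{passage} this is a traverse, say upward, and $\gamma$ contains no downward traverse of a translate of $B$. Enlarge $\sigma$ to contain the traverse and apply Lemma~\ref{count}.

(2) The track $\gamma$ contains a period of some periodic track $\ell'$, with band $B'$ and line $\Gamma'$. Suppose that $\gamma\ne\ell'$. By (1) and recurrence, $\gamma$ has segments that contain arbitrarily many disjoint traverses of translates of $B'$. A compact arc meets only finitely many translates of $\Gamma'$, so the translates of these segments in $\ell$ are arbitrarily long. Thus $\gamma$ contains a period of a translate of $\ell$, and it equals that translate by Lemma~\ref{rigid}(2).
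\end{proof}

\begin{lemma}\label{stable}
Suppose that $f|_N$ is non-wandering and that $\ell$ is the track of a birecurrent point $\ti z$. If the track $\gamma$ of another birecurrent point contains a period of $\ell$, then $\gamma=\ell$.
\end{lemma}

\begin{proof}
Otherwise $\gamma$ contains a traverse $[\phi,\psi]$ of $B$. This traverse need not be finite, so Lemma~\ref{passage}(3) does not suffice.

We first enlarge $[\phi,\psi]$ in $\gamma$, and replace $T$ by a power, so that the half planes $T^kR(\phi)$ and $T^kL(\psi)$, $k\in\Z$, are pairwise disjoint. If no non-trivial power of $T$ preserves $\psi$, then the $T^kL(\psi)$ are distinct components of $\ti N\setminus B$. Otherwise take a translate $g\psi$ that follows $\psi$ in $\gamma$. No non-trivial power of $g$ preserves $\psi$, so $g$ does not commute with $T$. The closure at infinity of $L(g\psi)\subset L(\psi)$ therefore misses the fixed points of $T$, and we can use $g\psi$ and a large power of $T$. Treat $\phi$ in the same way.

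Let $\beta$ be a transverse arc from $\phi$ to $\psi$. By Lemma~\ref{rigid}(1), a return sequence for $\ti z$ eventually lies in the stabilizer of $\ell$, which is cyclic. So there is a compact connected set $K$ such that the orbit of $\ti z$ meets $T^kK$ for arbitrarily large $k$. We take $K$ to be the union of $\beta$ and a compact subset of $B$ that contains $\ti z$ and a fundamental domain of $\Gamma$. Let $\delta$ be any properly embedded line that begins along $\phi$ and ends along $\psi$. Its ends are on opposite sides of $\Gamma$, and it misses $T^kK$ for large $|k|$. Hence $T^kK$ lies on one side of $\delta$ for $k\gg0$ and on the other side for $k\ll0$. Call these sides positive and negative.

First let $\delta$ consist of $\beta$ and two half leaves. It misses $T^k\phi$ and $T^k\psi$ for $k\ne0$. So a segment $[T^a\phi,T^b\psi]$ with $a$ and $b$ large in absolute value and of opposite signs would cross $[\phi,\psi]$. By Corollary~\ref{nocross}, no orbit runs from $T^aR(\phi)$ to $T^bL(\psi)$ when $|a-b|$ is large. In other words, $O=O[\phi,\psi]$ is disjoint from $O'=T^{-k}O$ for large $k$.

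Now let $\delta$ be a wall in $O$. For large $k$, the set $O'$ lies on the negative side of $\delta$, and $O$ lies on the positive side of $T^{-k}\delta$. The union $Y$ of $O'$ and the negative side of $T^{-k}\delta$ is connected and misses $O$. Each iterate of $Y$ is then connected, misses $O$ and contains $O'$. So all iterates of $Y$ lie on the negative side of $\delta$. But $Y$ contains $T^{-j}\ti z$ for large $j$, and the orbit of this point reaches the positive side.
\end{proof}

\section{Invariant annuli}\label{sec:annuli}

In this section $f|_N$ may have wandering points.

\begin{lemma}\label{cyclic}
Let $O\subset N$ be a connected open set in which birecurrent points are dense, with $f^q(O)=O$. If the image $H$ of $\pi_1(O)$ in $G$ is trivial or cyclic, then all birecurrent points in a lift $\ti O$ have the same periodic track.
\end{lemma}

\begin{proof}
We have $\ti f^q(\ti O)=a\ti O$, where $a$ normalizes $H$, so $\langle a,H\rangle$ is cyclic. Each birecurrent point of $\ti O$ has a return sequence in this group. By Corollary~\ref{alt}(1), its track is periodic under an element of the group. Two such tracks that share a leaf are equal. Since nearby points have tracks that share a leaf and $\ti O$ is connected, the lemma follows.
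\end{proof}

A \emph{rotating annulus} is an essential invariant open annulus $U\subset N$ in which birecurrent points are dense. Each lift $\ti U$ is $\ti f$-invariant, because $\pi_1(U)$ is its own normalizer. Let $\ell$ be the track given by Lemma~\ref{cyclic}. All points of $\cl\ti U$ have tracks contained in $\ell$, so $\cl\ti U$ lies in the band of $\ell$. Choose a core curve of $U$, also written $U$ in intersection numbers, and orient it in the direction of $\ell$.

Two disjoint oriented properly embedded lines are \emph{parallel} if the left side of one contains the left side of the other. Equivalently, the two forward ends do not link the two backward ends. The first item below is a version of a lemma in \cite{FH}, where it is deduced from homotopy Brouwer theory.

\begin{lemma}\label{parallel}
Let $\ti D$ be an $\ti f$-free disk.
\begin{enumerate}
\item If $\ti D$ meets disjoint lifts $\ti U_1,\ti U_2$ of rotating annuli, then their cores are parallel.
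\item If $\ti D$ meets two distinct lifts $\ti U,g\ti U$ of one rotating annulus, then $U\cdot g\ne0$. For every rotating annulus $U'$ disjoint from $U$, the number $U'\cdot g$ is zero or has the same sign.
\item The lifts of a rotating annulus form a locally finite family.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Join birecurrent points of $\ti U_1$ and $\ti U_2$ by an arc $\beta\subset\ti D$. In band coordinates for $\ti U_i$, the compact set $\beta\cap\cl\ti U_i$ lies in $\{|x|<c\}$ for some $c$. Let $P_i$ be the component of $\ti U_i\cap\{x>c\}$ that contains the forward end of the core. Let $Q_i$ be the component of $\ti U_i\cap\{x<-c\}$ that contains the backward end. Then $\ti f(P_i)\subset P_i$ and $\ti f^{-1}(Q_i)\subset Q_i$. By birecurrence, the sets
\[
P_1\cup\ti f^n(\beta)\cup P_2\qquad\text{and}\qquad Q_1\cup\ti f^{-n}(\beta)\cup Q_2
\]
are path connected for large $n$. They are disjoint, so the forward ends do not link the backward ends.

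(2) Take $p\in\ti U$ off the core. The intersection numbers are signed counts of the lifted cores that separate $p$ from $gp$. The corresponding lifted annuli all meet $\ti D$, so by (1) all signs agree. The cores of $\ti U$ and $g\ti U$ are parallel, so one of them is counted.

(3) Parallel lines are linearly ordered. So if a small disk meets $m$ lifts, then it meets the cores of at least $m-2$ of them.
\end{proof}

\section{An intermediate proposition}\label{sec:inter}

In this section $\cR=\emptyset$ and $I$ is a maximal isotopy for $F$ with $\Fix(I)\ne\emptyset$. Such an isotopy exists by the Standing Hypothesis and, in genus at least two, by the Lefschetz--Nielsen theorem. Let $N$ be a component of $S\setminus\Fix(I)$ and let $f=F|_N$. The annuli in the next statement may still contain fixed points.

\begin{prop}\label{inter}
There is a collection of pairwise disjoint connected open subsets of $N$, called \emph{pieces}, whose lifts are $\ti f$-invariant and which have the following properties.
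\begin{enumerate}
\item Each piece is an essential annulus or is as in Theorem~\ref{main}(2). Every invariant open annulus in $N$ lies in an annular piece.
\item If $z\in N$ lies in no piece, then $\alpha(z)\cup\omega(z)\subset\Fix(I)$.
\item If $A$ is an annular piece, then $F_\pm$ are continuous maps from $N\cap\fr A$ to the space of components of $\Fix(F)$.
\item If an end of an annular piece accumulates on a point of $N$, then it has a neighborhood that is an invariant annulus without fixed points.
\end{enumerate}
\end{prop}

A limit set that consists of fixed points is connected, so (2) gives meaning to $F_\pm$ in (3).

\begin{proof}
If $N$ is an annulus it is the only piece, so assume that it is not.

\medskip\noindent\emph{The annular pieces.}
Suppose that $\ell$ is periodic and is the track of a birecurrent point. By Lemma~\ref{rigid}(1) its stabilizer is cyclic, and we take $T$ to be the generator. Let $\ti X(\ell)$ be the set of points that have a neighborhood in which all birecurrent points have track $\ell$. These sets are open, $\ti f$-invariant and pairwise disjoint, so $\ti X(\ell)/T$ embeds in $N$. Let $X\subset N$ be the union of their images.

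By Lemma~\ref{stable}, $\ti X(\ell)$ contains every point whose track contains a period of $\ell$. In particular $X$ contains all periodic points of $f$. A frontier point of $\ti X(\ell)$ has a track that lies in $\ell$ and contains no period. Its orbit stays in $\cl\ti X(\ell)\subset B$ with bounded $x$-coordinate, and so leaves every compact subset of the annulus $\hat N=\ti N/T$.

Give $N$ a hyperbolic metric whose limit set is the whole circle. Then $\ti f$ extends to that circle by the identity (see \cite[Section 2.3]{GLP}). Each end of $\hat N$ that is not a cusp thus acquires a boundary circle of fixed points with rotation number zero. By Theorem~\ref{cont},
\begin{equation}\label{zero}
r=0\ \text{ at each non-escaping frontier point of $\ti X(\ell)/T$ in this bordered annulus.}
\end{equation}

Let $A$ be a component of $X$, with homeomorphic lift $\hat A\subset\ti X(\ell)/T$. Both are periodic. By Lemma~\ref{cyclic}, $A$ contains every disk in $N$ bounded by a simple closed curve in $A$, since adding these disks does not change the image of $\pi_1(A)$. So $A$ is a disk or an essential annulus.

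Suppose that $A$ is a disk. Its recurrent points have a common rotation number $p/q$ in $\hat N$, and $p\ne0$ because $\ti f$ has no recurrent points. Take $y\in\hat N\cap\fr\hat A$. By \eqref{zero} and the continuity of $r$, the point $y$ is escaping. So $\hat N$ has a cusp, and the orbit of $y$ tends to it in both directions.

Arbitrarily near $y$ there are lifts $w$ of birecurrent points whose tracks share a leaf with $\ell$ but differ from $\ell$. Since $T$ is peripheral, it has zero intersection with all of $G$. By Corollary~\ref{alt}(1), the track of $w$ therefore contains no segment $[\phi,T^k\phi]$. Hence the returns of $w$, in both time directions, leave every compact subset of $\hat N$. They stay out of the cusp, so they tend to the other end. We have found orbits that run in both directions between arbitrarily small neighborhoods of the two ends, contrary to Theorem~\ref{PB}(2).

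So $A$ is an essential annulus. Disjoint essential annuli in $\hat N$ are linearly ordered, and the map preserves this order. Thus the periodic annulus $\hat A$ is invariant. The annular pieces are the components of $X$. They contain all invariant annuli by Lemma~\ref{cyclic}.

\medskip\noindent\emph{The other pieces.}
Let $O\subset N\setminus\cl X$ be connected, open and periodic. By Lemma~\ref{cyclic}, the stabilizer $H$ of a lift $\ti O$ is non-abelian, so it contains two elements whose axes cross. Any two connected open $H$-invariant sets therefore meet. In particular
\begin{equation}\label{meet}
\ti f^j(\ti O)\cap\ti O\ne\emptyset\quad\text{for all }j.
\end{equation}
If $O$ is a component of an invariant open set, it follows that $\ti O$ is invariant. Return sequences for birecurrent points of $\ti O$ then eventually lie in $H$. The tracks of these points are not periodic, so Corollary~\ref{alt}(1) gives two loops in $O$ with non-zero intersection number. Thus $O$ has positive genus.

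Consequently $N\setminus\cl X$ contains at most $\genus(S)$ pairwise disjoint non-empty invariant open sets. Take a family of the largest possible size, and replace each member by the interior of its closure in $N$. These are the remaining pieces. By maximality their union is dense in $N\setminus\cl X$, and $f$ is transitive on each of them. By \eqref{meet} they are connected.

Let $O_1$ and $O_2$ be non-empty $f^q$-invariant open subsets of one such piece. Some $O_1\cap f^{-j}(O_2)$ is non-empty. Applying \eqref{meet} to one of its components gives $O_1\cap O_2\ne\emptyset$. So $f^q$ is transitive, and (1) is proved.

\medskip\noindent\emph{Proof of (2).}
For a piece $P$, let $H(P)$ be the image of $H_1(P,\Z)$ in $H_1(S,\Z)$. Disjoint simple closed curves represent only finitely many homology classes, so only finitely many subgroups occur. Choose $P$ so that $z$ is a limit of birecurrent points $w$ lying in pieces $P'$ with $H(P')=H(P)$.

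Let $u\subset P$ be a simple closed curve, and let $\eta$ be a closed $1$-form dual to it. We claim that $\int_{I^n(z)}\eta$ is bounded. The trajectory $I^n(x)$ of a point in a piece is homotopic to a path in that piece. So the integrals are uniformly bounded for $x$ in pieces other than $P$, and also for $x\in P$ if $P$ is an annulus. If $P$ is not an annulus, it is the interior of its closure. In both cases $z$ is a limit of such points $x$, and the claim follows.

Suppose that $\omega(z)$ meets $N$. Then there are a small disk $\ti D$, a leaf $\phi$ and elements $g_j\in G$ such that the orbit of $\ti z$ visits $g_1\ti D,g_2\ti D,\dots$ and crosses the distinct leaves $g_1\phi,g_2\phi,\dots$ in order. By the claim, $u\cdot g_j$ is bounded for each $u$. Since $H(P)$ is finitely generated, there are $j<k$ such that $T=g_kg_j^{-1}$ has zero intersection with $H(P)$.

For $\ti w$ close to $\ti z$, with $w$ as above, $\gamma(\ti w)$ contains $[g_j\phi,Tg_j\phi]$, and the returns of $\ti w$ have homology classes in $H(P)$. By Corollary~\ref{alt}(1), $\gamma(\ti w)$ is the periodic track generated by this segment. The segment also lies in $\gamma(\ti z)$, so $z\in X$, a contradiction. The argument for $\alpha(z)$ is symmetric.

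\medskip\noindent\emph{Proof of (3).}
We show that there are no $z_n\to z$ and $k_n\to+\infty$ with $f^{k_n}(z_n)\to y$, where all these points lie in $N\cap\fr A$. Suppose that there are. Let $\ti A$ be a lift, with track $\ell$ and core $\ti c$. By Lemma~\ref{parallel}(3), and because frontier tracks contain no period, we may assume that $\ti z_n\to\ti z$ and $\ti f^{k_n}(\ti z_n)\to\ti y$ in $\fr\ti A$. Let $t=\sup\gamma(\ti z)\in\ell=\R$. Then $x(\ti f(\ti y))>x(\ti y)\ge t$. So there is $\epsilon>0$ such that $\gamma(\ti z_n)\supset[t-\epsilon,t+\epsilon]$ for large $n$.

Near such a $\ti z_n$, and on the same side of $\ti c$ as $\ti z$, choose a birecurrent point $\ti w$ whose track contains $[t-\epsilon,t+\epsilon]$ and is not $\ell$. If a half line of $\gamma(\ti w)$ lay in $\ell$, then $\gamma(\ti w)$ would be periodic by Corollary~\ref{alt}(2), and equal to $\ell$ by Lemma~\ref{stable}. So $\gamma(\ti w)$ contains a passage $[\phi,\psi]$ through $B$. The set $O[\phi,\psi]$ contains $\ti w$ and misses $\cl\ti A$. Let $\delta$ be a wall in it. Since $f$ preserves the ends of $A$, the orbit of $\ti z$ stays between $\ti c$ and $\delta$.

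The forward orbit of $\ti z$ also eventually stays in the closed strip of $\ti N$ bounded by the leaves $t\pm\epsilon$. Each of $\ti c$ and $\delta$ meets this strip in a compact set and separates its two ends. So the forward orbit of $\ti z$ is bounded, a contradiction.

Hence, given $z\in N\cap\fr A$ and a neighborhood of $\Fix(F)$, there is a time after which all nearby points of $\fr A$ stay in that neighborhood. Therefore, for each partition of $\Fix(F)$ into two closed sets, the one that contains $\omega(z)$ is a locally constant function of $z$. This is the continuity of $F_+$, and $F_-$ is symmetric.

\medskip\noindent\emph{Proof of (4).}
Let $e$ be the given end. It does not face a cusp of $\hat N$, since otherwise Lemma~\ref{cyclic} would show that $A$ contains a neighborhood of the cusp. So the part of $\fr\hat A$ on the side of $e$, taken in the bordered annulus, is compact and invariant. By \eqref{zero} and Theorem~\ref{cont}, $e$ has a connected open neighborhood in $A$ whose non-escaping points satisfy $|r|<1/2$. The union $O$ of its iterates is connected and has the same property.

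Fixed points in $A$ have non-zero integer rotation number, so $O$ contains none. Suppose that a compact component $Z$ of $A\setminus O$ contains one. Then $Z$ is an invariant inessential continuum, so $r$ equals a non-zero integer on $Z$. As $Z$ meets $\cl O$, this contradicts the continuity of $r$. The union of $O$ with the compact components of $A\setminus O$ is the required annulus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} when $\cR=\emptyset$]
Let $\V$ consist of the non-annular pieces of all the components $N$. For each annular piece $A$, apply Theorem~\ref{sphere} to the sphere $A^*$ obtained by adding its two ends. Let $\cA$ consist of all the annuli produced in this way. Items (1) and (2) follow from Proposition~\ref{inter}(1). For points in no piece, item (3) is Proposition~\ref{inter}(2).

By Proposition~\ref{inter}(4), an end of $A$ that accumulates in $N$ has a neighborhood inside an element of $\cA$. It is therefore an isolated fixed point of $A^*$, and is not a limit of any orbit outside that element. Every other end accumulates on a continuum in $\Fix(I)$. Replacing such ends by their continua turns each remaining component of the fixed point set of $A^*$ into a connected subset of $\Fix(F)$. So (3) holds for points of $A$. Density follows from (3), because recurrent points are dense.

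If $U\in\cA$ lies in $A$, the same remark shows that $\fr_\M U$ is the disjoint union of the two closed subsets $A\cap\fr_\M U$ and $\fr A\cap\fr_\M U$ of $\M$. Item (4) holds on the first by Theorem~\ref{sphere} and on the second by Proposition~\ref{inter}(3).
\end{proof}

\section{Reducing curves}\label{sec:twist}

We now suppose that $\cR\ne\emptyset$. The goal of this section is the following.

\begin{prop}\label{twist}
There are pairwise disjoint invariant open annuli $W_\sigma\subset\M$, for $\sigma\in\cR$, such that $W_\sigma$ is homotopic to $\sigma$. For a suitable lift, the rotation number is a continuous proper map $r:W_\sigma\to(0,1)$. Each $W_\sigma$ contains an invariant continuum $K_\sigma$ that divides it into two essential annuli.
\end{prop}

Assume for now that $\genus(S)\ge2$. Write $S=\HH/G$ and take the curves of $\cR$ to be geodesics. Fix a lift $e_0$ of $\sigma\in\cR$, with stabilizer $\langle T\rangle$. Let $C_1$ and $C_2$ be the adjacent complementary domains of the preimage of $\cR$. As in \cite[Section 7]{FH}, there are lifts $\Phi_i$ of $F$ that fix the ideal points of $C_i$ and commute with $\Stab(C_i)$. For a suitable choice of $T$ we have $\Phi_1=T^k\Phi_2$ with $k\ge1$. Let $A_\sigma$ be the closed annulus obtained by compactifying $\HH/T$. With respect to $\Phi_1$, its boundary circles have rotation numbers $0$ and $k$.

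A \emph{rough half plane} is a connected open $T$-invariant set that agrees with one side of $e_0$ outside a bounded neighborhood of $e_0$.

\begin{lemma}\label{leak}
Let $P$ and $Q$ be disjoint rough half planes with $\Phi_1(P)\subset P$ and $\Phi_1^{-1}(Q)\subset Q$. Then no $\Phi_1$-orbit meets both.
\end{lemma}

\begin{proof}
We assume that some orbit meets both, and show that $F$ has positive entropy. Let $\Phi$ be the $\Phi_i$ for which $C_i$ is on the side of $Q$. For $e=ge_0$ and $n\in\Z$, put $P_n(e)=g\Phi^n(P)$ and $Q_n(e)=g\Phi^n(Q)$. The sets $P_n(e)$ decrease with $n$, and the sets $Q_n(e)$ increase. A lift $c$ of $F^d$ acts on the lifts of $\sigma$ through their endpoints, and $cP_n(e)=P_{n+d}(ce)$, and likewise for $Q$.

Call the sides of $e$ that correspond to $P$ and $Q$ positive and negative. Write $e<e'$ if the positive side of $e$ properly contains that of $e'$. There is $D$ with the following property.
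\begin{itemize}
\item[($*$)] Suppose that at least $D$ lifts of $\sigma$ separate $e$ from $e'$, and that a side of $e$ is disjoint from a side of $e'$. Then the corresponding sets $P_n$ or $Q_n$, with the same index $n$, are disjoint.
\end{itemize}
This is clear for $n=0$, and follows in general by applying $\Phi^n$. Write $e\ll e'$ if $e<e'$ and at least $D$ lifts separate them.

\smallskip\noindent\emph{Step 1: there are $u_0\ll u_1\ll u_2\ll u_3$ and $a>0$ with $Q_a(u_0)\cap P_{-a}(u_3)\ne\emptyset$.}
Some open set $Q\cap\Phi^{-s}(P)$ contains a lift $\ti z$ of a recurrent point. Its returns give $n_j>0$ and $e_j$ with $n_{j+1}\ge n_j+s$ and $\ti z\in Q_{-n_j}(e_j)\cap P_{-n_j-s}(e_j)$. The $e_j$ are distinct because $P_n(e)\cap Q_n(e)=\emptyset$. For any finitely many $j$ and all large $n$, the point $\ti z$ lies in every $Q_n(e_j)$ and in every $P_{-n}(e_j)$.

Given a family of lifts $e$ with pairwise disjoint positive sides, a point lies in $P_0(e)$ for a bounded number of them. Applying powers of $\Phi$ gives the same bound for every $P_n$, and likewise for $Q_n$ and negative sides. By Ramsey's theorem, infinitely many of the $e_j$ are therefore pairwise comparable. This proves Step 1. After a translation we may assume that $u_1=e_0$.

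\smallskip\noindent\emph{Step 2: there is $b>0$ with the following property. If $u\ll v\ll w$ and $Q_n(u)\cap P_l(w)\ne\emptyset$, then there are two choices of $v\ll v'\ll w'$ with $Q_n(u)\cap P_{l-b}(w')\ne\emptyset$, and the two lifts $v'$ have disjoint positive sides.}
By equivariance we may assume that $v=e_0$ and $l=0$. Then $n>0$ by ($*$). Identify $e_0$ with $\R$ so that $T$ is the unit translation. The half plane cut off by any other lift $e$ is disjoint from its $T$-image, so it projects orthogonally to an interval of length at most one. Let $\pi(e)$ be the midpoint of this interval.

Let $J$ be a large constant, and let $c=T^i\Phi^{-j}$ with $j\in\{a,a+J\}$. Step 1 gives $Q_0(cu_0)\cap P_{-b}(cu_3)\ne\emptyset$, where $b=2a+J$. Moreover
\[
\pi(cu_0)=i+O(1),\qquad \pi(cu_3)=i\pm jk+O(1),
\]
with a fixed sign and with errors independent of $i$ and $j$. For one of the two values of $j$ we have $|\pi(u)-\pi(w)\pm jk|\ge J/2$. We can then choose $i$ so that $\pi(cu_0)-\pi(u)$ and $\pi(cu_3)-\pi(w)$ have opposite signs and absolute values greater than $3$, and so that the same is true for $i+1$.

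For both choices the pair $(cu_0,cu_3)$ links the pair $(u,w)$. Hence the connected open sets
\[
Q_n(u)\cup P_0(w)\qquad\text{and}\qquad Q_0(cu_0)\cup P_{-b}(cu_3)
\]
meet. The lifts that separate $u$ from $e_0$ also separate it from $cu_0$, and similarly for $w$ and $cu_3$. By ($*$) and monotonicity, the intersections $Q_n(u)\cap Q_0(cu_0)$, $P_0(w)\cap P_{-b}(cu_3)$ and $P_0(w)\cap Q_0(cu_0)$ are empty. So $Q_n(u)$ meets $P_{-b}(cu_3)$. Take $v'=cu_2$ and $w'=cu_3$. The two choices differ by $T$, which proves Step 2.

\smallskip\noindent\emph{Step 3: counting.}
Start with $u_0\ll u_1\ll u_3$, apply Step 2 $m$ times, and put $n=a+mb$. We obtain $2^m$ distinct lifts $w>u_1$, each with a point $\ti y\in Q_n(u_0)\cap P_{-n}(w)$. The pairs $(u_0,w)$ lie in different $G$-orbits, since each non-trivial element of the stabilizer of $u_0$ moves the positive side of $u_1$ off itself.

By ($*$), $\ti y$ lies in neither $Q_{-n}(u_0)$ nor $P_n(w)$. So there are $i,i'\in[-n,n)$ with $\ti y\in Q_{i+1}(u_0)\setminus Q_i(u_0)$ and $\ti y\in P_{i'}(w)\setminus P_{i'+1}(w)$. Then $\Phi^{-i}(\ti y)$ is within a fixed distance of the geodesic $\Phi^{-i}u_0$, and $\Phi^{-i'}(\ti y)$ is within a fixed distance of the geodesic $\Phi^{-i'}w$.

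For small $\epsilon$, two $F$-orbits that are $\epsilon$-close during $[-n,n]$ have lifts with the same property. So each point of an $\epsilon$-spanning set for this time interval accounts for $O(n^2)$ of our $G$-orbits of pairs. The entropy of $F$ is therefore at least $(\log2)/2b$.
\end{proof}

We also need a remark from \cite[Section 10]{FH}: if a birecurrent point has a lift to some cover whose orbit has compact closure, then that lift is birecurrent. Indeed, the orbit closure meets the fiber in a finite set, and distinct points in a fiber stay uniformly apart. Along a sequence of return times the lifted iterates therefore converge to a permutation of this finite set, so each of its points is recurrent.

\begin{proof}[Proof of Proposition~\ref{twist}]
Suppose first that $\genus(S)\ge2$. Theorem~\ref{PB}(2), applied to $A_\sigma$, gives a rough half plane $P$ with $\Phi_1(P)\subset P$. Let $Q$ be the component of $\HH\setminus\cl P$ that is a rough half plane. By Lemma~\ref{leak}, the invariant set $\bigcup_n\Phi_1^n(P)$ misses $Q$, so it too is a rough half plane. Do this for every curve of $\cR$, and translate. Each lift of a curve of $\cR$ now determines a partition of $\HH$ into two \emph{rough sides}. They agree with its two sides outside a uniformly bounded neighborhood of it, and they are invariant under the lifts of $F$ that preserve it.

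Lemma~\ref{leak} also shows that no essential simple closed curve in the interior of $A_\sigma$ is disjoint from its image. Let $r$ be the forward rotation number on $A_\sigma$ for $\Phi_1$. By Theorem~\ref{PB}(1), the set $\Lambda=\{0<r<1\}$ is non-empty. We claim that each $\hat z\in\Lambda$ has a neighborhood in which recurrent points of $A_\sigma$ are dense.

Let $\ti z\in\HH$ be a lift of $\hat z$. If $e\ne e_0$ bounds $C_i$, then the closure of the rough side of $e$ away from $C_i$ is $\Phi_i$-invariant and has bounded projection to $e_0$. It does not contain $\ti z$, because $r(\hat z)\ne0,k$. These sets are locally finite, so a neighborhood of $\ti z$ misses all of them. A point $\ti w$ of this neighborhood lies in one of the rough sides of $e_0$. For the corresponding $i$, its $\Phi_i$-orbit stays a bounded distance from $C_i$. So if $\ti w$ projects to a birecurrent point of $S$, then it projects to a birecurrent point of the domain cover $\bar C_i=\HH/\Stab(C_i)$.

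The map induced by $\Phi_i$ on $\bar C_i$ is isotopic to the identity, so Sections~\ref{sec:fol} and~\ref{sec:tracks} apply to it. Some $\hat y\in\omega(\hat z)$ is an interior point whose lifts are fixed by neither $\Phi_1$ nor $\Phi_2$. Otherwise $\omega(\hat z)$ would lie in one of two disjoint compact invariant sets, on which the rotation numbers are $0$ and $k$. The images of $\hat z$ and $\hat y$ in $\bar C_i$ thus lie in one component $N$ of the complement of the fixed set of a maximal isotopy.

Two late visits of $\hat z$ near $\hat y$ give a segment $[\phi,a\phi]$ in its track, where $a\in\pi_1(N)$ maps into $\langle T\rangle\subset\Stab(C_i)$. Since $T$ is peripheral in $\bar C_i$, the element $a$ has zero intersection with everything. If $\ti w$ is close enough to $\ti z$, its track contains the same segment, and so is $a$-periodic by Corollary~\ref{alt}(1). By Lemma~\ref{rigid}(1), its returns eventually commute with $a$, and so they map into $\langle T\rangle$. Hence $\ti w$ projects to a recurrent point of $A_\sigma$. This proves the claim.

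By Theorem~\ref{cont}, $\Lambda$ is open and $r$ is continuous on $\cl\Lambda$. Let $W$ be a component of $\{s<r<t\}$, where $0\le s<t\le1$. It is periodic, and $r\in\{s,t\}$ on its non-empty frontier. So $r$ is not constant on $W$, and therefore $W$ is essential. Suppose that a simple closed curve in $W$ bounds a disk that is not contained in $W$. For small $\epsilon$, this disk contains a component of $\{s<r<s+\epsilon\}$ or of $\{t-\epsilon<r<t\}$, contrary to what we have just shown. So $W$ is an essential annulus, and being periodic it is invariant.

Take $(s,t)=(0,1)$. Then $W$ has no fixed points and $r:W\to(0,1)$ is proper. Two disjoint subintervals of $r(W)$ give two disjoint essential invariant annuli in $W$. We let $K_\sigma$ be the continuum between them.

It remains to check that these annuli, one for each $\sigma$, project injectively to disjoint subsets of $S$. If not, some point of $\HH$ lies in the strips associated with $e_0$ and with another lift $e$ of a curve of $\cR$. By properness, its $n$th image under $\Phi_1$ stays a bounded distance from the geodesic $\Phi_1^ne$. The projection of that geodesic to $e_0$ moves with speed $0$ or $k$. This contradicts $0<r<1$.

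Finally suppose that $S$ is the torus. Lift $F$ to the open annulus that corresponds to $\sigma$, choosing a lift with a fixed point. We use two facts from \cite{ATG}. A non-trivial vertical rotation interval implies positive entropy, and if this interval is $\{0\}$ then all orbits are bounded. By the remark above, the lift is therefore non-wandering, so $r$ is continuous. The generating covering translation changes $r$ by the non-zero twist exponent. Hence $\Lambda=\{0<r<1\}$ is non-empty and relatively compact, and it projects injectively to $S$. The construction of $W_\sigma$ and $K_\sigma$ now proceeds as before.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We may assume that $\cR\ne\emptyset$. The components $S_i$ of $S\setminus\bigcup K_\sigma$ are invariant, and they correspond to the components of $S\setminus\bigcup\cR$. Each $F|_{S_i}$ is homotopic to the identity. So on the closed surface $S_i^*$ obtained by adding the ends, the extension of $F$ is isotopic to the identity relative to the ends. Choose a maximal isotopy that fixes the ends. If $S$ is the torus, then $S_i^*$ is a sphere, and we require the isotopy to fix a third point as well.

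Apply Section~\ref{sec:inter} to each $S_i^*$. No annular piece contains neighborhoods of two of the added ends, since it would then be all of $S_i$. The two halves of $W_\sigma\setminus K_\sigma$ therefore lie in maximal annuli $U$ and $U'$ that belong to distinct annular pieces $A$ and $A'$. Replace $U$ and $U'$ by the annulus $U\cup K_\sigma\cup U'$, and keep all the other sets. This defines $\cA$ and $\V$.

Items (2) and (3) are inherited from the $S_i^*$, and so is (4) for the annuli that were not changed. The frontier in $\M$ of $U\cup K_\sigma\cup U'$ is the disjoint union of three closed sets, contained in $A$, in $A'$ and in $\fr A\cup\fr A'$. We already know (4) on the first two. It holds on the third by Proposition~\ref{inter}(3).

For (1), we must show that every invariant open annulus $Y\subset\M$ lies in an element of $\cA$. This is clear unless $Y$ meets some $W_\sigma$ without being contained in it. In that case each component of $Y\cap W_\sigma$ is periodic and is not relatively compact in $W_\sigma$. So $r$ is not constant on it, and it is essential. Two disjoint essential curves in $Y\cap W_\sigma$ cobound an annulus in $Y$ and an annulus in $W_\sigma$. These coincide, since otherwise they would cover $S$ and $F$ would have no fixed point. Thus $Y\cap W_\sigma$ is connected, and $Y\cup W_\sigma$ is an annulus homotopic to $\sigma$. By the same argument it meets no other $W_{\sigma'}$. Removing $K_\sigma$ from it leaves two invariant annuli, which lie in $U$ and $U'$. \qed

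\section{Proofs of Theorems~\ref{ham} and~\ref{rot}}

Let $F$ be Hamiltonian. Choose a maximal isotopy $I$ with $\Fix(I)\neq\emptyset$ and $\int\rho\,d\mu=0$, and use the pieces of Proposition~\ref{inter}. Almost every point lies in $\Fix(I)$, where $\rho=0$, or is a birecurrent point of a piece $P$. For almost every point of the second kind, $\rho=\lim[g_j]/n_j$ along a return sequence, so $\rho\in H(P)\otimes\R$.

\begin{proof}[Proof of Theorem~\ref{ham}]
Suppose that $V\in\V$. Let $z\in V$ be birecurrent, and let $T$ be a late term of a return sequence. Then $[T]\in H(V)$, and $\gamma(\ti z)$ contains a period of a $T$-periodic track $\ell$. By Corollary~\ref{alt}(1), $\gamma(\ti z)$ contains a long traverse of its band $B$, say upward. By Lemma~\ref{passage}(2) and Corollary~\ref{nocross}, no orbit track contains a downward traverse of a translate of $B$.

By Corollary~\ref{alt}(2), the track of each birecurrent point of $V$ has a segment with no translate in $\ell$. So Lemma~\ref{count} gives $T\cdot\rho\ge0$ almost everywhere in $V$. Almost every point of a small neighborhood of $z$ returns to it with positive frequency, and each visit produces an upward traverse within bounded time. So $T\cdot\rho>0$ almost everywhere in that neighborhood. Outside $V$ we have $T\cdot\rho=0$ almost everywhere, because the pieces are disjoint. This contradicts $\int\rho\,d\mu=0$, so $\V=\emptyset$.

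The same frequency argument shows that for each annular piece $A$, the class $\int_A\rho\,d\mu$ is a positive multiple of the class of the oriented core. Lemma~\ref{parallel}(2) and $\int\rho\,d\mu=0$ now give:
\begin{itemize}
\item[($\dagger$)] an $\ti f$-free disk meets at most one lift of each rotating annulus.
\end{itemize}
By the same lemma, ($\dagger$) also holds whenever $N$ is planar, even if there are wandering points. It has two consequences.
\begin{itemize}
\item[(a)] If $U$ is a rotating annulus, then $\pi_1(\Int_N\cl_NU)$ has cyclic image in $G$. Indeed, each lift of this set contains exactly one lift of $U$.
\item[(b)] Suppose that $E$ is connected and open, and that $E\cup f^n(E)$ lies in a free disk $D$, with $n\ne0$. Choose lifts with $\ti E\subset\ti D$ and $\ti f^n(\ti E)\subset g\ti D$. Then $g\ne1$, and $g$ preserves every lift of a rotating annulus that meets $\ti E$.
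\end{itemize}
For an annular piece $A\subset N$, let $\Sigma$ be the sphere obtained by adding two fixed ends to the annular cover $\hat N$, and regard $A$ as a subset of $\Sigma$. Both components of $\Sigma\setminus A$ contain fixed points. Any three fixed points of $\Sigma$ are fixed by some maximal isotopy.

We claim that each $U\in\cA$ equals $W=\Int_\M\cl_\M U$. Let $A$ be the piece that contains $U$. By (a) and Lemma~\ref{cyclic}, $W\subset A$. By Brouwer's theorem, both sides of $U$ in $\Sigma$ contain fixed points. Suppose that three components of $\Sigma\setminus W$ contain fixed points. Choose three fixed points in distinct components, not all on one side of $U$, and a maximal isotopy that fixes them. Then $U$ is a rotating annulus for this isotopy, while the image of $\pi_1(W)$ is not cyclic. This contradicts (a). So exactly two components contain fixed points. The union of $W$ with the other components is an invariant annulus in $A$ without fixed points. By maximality it equals $U$, which proves the claim.

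Next let $x\in\W_0$, and choose a small neighborhood $E$ of $x$ as in (b). The birecurrent points of $\ti E$ have $g$-invariant periodic tracks that share a leaf, so they all have the same track. Thus $E$ lies in an annular piece $A$ whose lift is $g$-invariant. It follows that the hypothesis of (b) still holds in $\Sigma$.

Suppose that $E$ meets distinct $U_1,U_2\in\cA$. Each of the three components of $\Sigma\setminus(U_1\cup U_2)$ contains a fixed point. For the middle one this follows from maximality. Choose a maximal isotopy that fixes a point in each. Then $U_1$ and $U_2$ are non-homotopic rotating annuli, contrary to (b). So $E$ meets only one $U\in\cA$, and $E\subset U$ by the claim. Hence each component of $\W_0$ lies in an element of $\cA$. Applying the claim again gives $\W\subset\bigcup_{U\in\cA}U$.

For the converse, note that $\W_0$ contains every point whose $\omega$-limit set meets $\M$. So $\W_0\cap U$ is dense in $U$, and it suffices to show that it is connected. Let $W_0$ be one of its components, and suppose that $W_0$ has period $q\ge2$. Choose $x\in U\cap\fr W_0$ that is accessible from $W_0$. Since $x\notin\W_0$, it is not periodic. An arc from $x$ to $F^q(x)$ with interior in $W_0$ is disjoint from its image, so it lies in a free disk. This contradicts $x\notin\W_0$. So $W_0$ is invariant, and by Brouwer's theorem it is essential in $U$. Two such components would be joined by the invariant continuum between them. This continuum lies in $\W_0$, so there is only one component.
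\end{proof}

\begin{proof}[Proof of Theorem~\ref{rot}]
The non-separating annular pieces fall into finitely many isotopy classes. For each class $c$, with a chosen orientation, let $X_c$ be the union of these pieces. Let $A_c$ be the corresponding annular cover of $S$, with the lift determined by $I$. In genus at least two, compactify $A_c$ by two circles of fixed points with rotation number zero. On the torus, all orbits in $A_c$ are bounded, since they lie between invariant annuli. Let $\hat X_c$ be the union of the lifts of the pieces in $X_c$ that are essential in $A_c$.

By Theorem~\ref{cont}, $r$ is continuous on $\cl\hat X_c$. A frontier point of $\hat X_c$ either lies on $\partial A_c$, or projects to a point in no piece, whose $\omega$-limit set lies in $\Fix(I)$. In both cases $r=0$. So the function $R:S\to H_1(S,\R)$ that equals $r\,[c]$ on each $X_c$, and vanishes elsewhere, is continuous and invariant.

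Since $\V=\emptyset$, every birecurrent point lies in $\Fix(I)$ or in an annular piece. Computing along return times shows that $\rho=R$ almost everywhere for every invariant probability measure. So for each closed $1$-form $\eta$, the continuous function $x\mapsto\int_{I^1(x)}\eta-\langle\eta,R(x)\rangle$ has integral zero for every invariant probability measure. Its Birkhoff averages therefore converge uniformly to zero. Since $R$ is invariant, this says that $\frac1n\int_{I^n(x)}\eta$ converges uniformly to $\langle\eta,R(x)\rangle$.
\end{proof}

\end{document}
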